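# Reconstructing arithmetic from automorphism groups, and foundational theories from categories of models

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every isomorphism between the automorphism groups of two countable recursively saturated models of Peano arithmetic is induced by a unique isomorphism of the models. This answers a question of Schmerl. By a related method, every completion of PA or ZF is determined up to piecewise bi-interpretability, among all countable theories, by its bare category of models.

## 1. Introduction

Write Mod(T) for the category of models of T and elementary embeddings. Zayton [Z] shows that a piecewise interpretation has a semantic dual, a functor between categories of models, and that piecewise bi-interpretable theories have equivalent categories of models. We study the converse problem of recovering definable structure from maps between models. It has two classical forms.

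**Automorphism groups.** Kaye, Kossak and Kotlarski [KKK] began the study of what Aut(M) determines about a countable recursively saturated M ⊨ PA. The strongest known results assume that M and N are *arithmetically* saturated, where Lascar's small index theorem [L2] applies. For such models, Aut(M) ≅ Aut(N) implies that:

- M and N have the same standard system (Kossak–Schmerl [KS1]);
- the Turing jumps of Th(M) and Th(N) are Turing equivalent (Schmerl [S], following Nurkhaidarov [N]).

Schmerl [S, Question 7] asks whether nonisomorphic countable recursively saturated models can have isomorphic automorphism groups. He notes that this is open even for arithmetically saturated models. We prove that they cannot.

**Theorem A.** *Let M and N be countable recursively saturated models of PA. For every isomorphism of abstract groups α: Aut(M) → Aut(N) there is a unique isomorphism ι: M → N such that α(g) = ιgι⁻¹ for all g.*

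In particular, Aut(M) determines M, and every automorphism of Aut(M) is inner.

**Categories of models.** Makkai [M] recovers any theory from its category of models equipped with ultraproduct structure. For the bare category, Lascar [L1] obtained a positive answer for ω-categorical theories satisfying a finiteness condition. In general the answer is negative [BH]; see also [BEKP]. We show that it is positive for the usual foundational theories.

A one-sorted theory is a *Vaught theory* if, for some formula x ∈ z, it proves for each n ≥ 0

$$\forall x_1\dots x_n\,\exists z\,\forall x\,\Big(x\in z\leftrightarrow \bigvee_i x=x_i\Big).$$

A theory has *no definable symmetries* if there is a finite set of ∅-definable relations such that, in every model, the identity is the only parametrically definable permutation preserving them. All extensions of PA and of ZF in their own languages have both properties, the second by induction or ∈-induction.

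**Theorem B.** *Let T be a complete countable Vaught theory, let T′ be any countable theory, possibly many-sorted, and let Φ: Mod(T) → Mod(T′) be an equivalence of categories.*

*(a) For every countable K ⊨ T, the elementary diagrams of K and Φ(K) are piecewise bi-interpretable.*

*(b) If T has no definable symmetries, then T and T′ are piecewise bi-interpretable, by a bi-interpretation whose semantic dual is naturally isomorphic to Φ.*

The extra hypothesis in (b) cannot be dropped (§5.6). Visser [V] and Enayat [E] proved that distinct extensions of PA, respectively ZF, are never bi-interpretable. Theorem B strengthens their theorems.

**Corollary C.** *Two extensions of PA in the language of arithmetic have equivalent categories of models only if they have the same theorems. The same holds for extensions of ZF in the language of set theory.*

**Method.** When one group is the automorphism group of two sufficiently saturated structures, its orbits are type-definable in both. We use partition arguments to express definable relations through finitely many orbits, using only intersections and projections. These expressions transfer from one structure to the other, and compactness then gives definability.

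Sections 2–4 prove Theorem A. Section 5, which is independent of them, proves Theorem B and Corollary C.

## 2. Preliminaries on arithmetic

In §§2–4, M and N are countable recursively saturated models of PA, and G = Aut(M) has the topology of pointwise convergence. Our general reference is [KS].

"Coded" means finite in the sense of the model. We identify coded objects, including tuples, with their canonical codes. Formulas and Skolem terms are standard, and "definable" allows parameters. The orbits of a stabilizer $G_a$ are the realized types over a, and the fixed points of $G_a$ are the elements of dcl(a).

Write $z\sim_e z'$ if φ(z,j) ↔ φ(z′,j) for all parameter-free φ and all j < e.

**Lemma 2.1.** *Let F be coded, with $(z,x)\sim_e(z,x')$ for all x, x′ ∈ F. For every w₀ there is $w\in G_zw_0$ with $(z,w,x)\sim_e(z,w,x')$ for all x, x′ ∈ F.*

*Proof.* The requirements on w form a recursive type over z, w₀, F, e. A finite part of tp(w₀/z) is satisfied by an element of dcl(z), and any such element satisfies all the other requirements. ∎

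Call a subset of Nⁿ *closed* if it is defined by a recursive set of formulas with finitely many parameters. Recursive saturation gives the following.

- **(C1)** Definable sets and orbits of stabilizers are closed. Finite intersections, products and projections of closed sets are closed.
- **(C2)** A recursive intersection of definable sets, over fixed parameters, that is empty is empty at a finite stage. In particular, disjoint closed sets are separated by a definable set.
- **(C3)** A closed set contained in some dcl(c) is finite.

## 3. Topological isomorphisms

In this section α: Aut(M) → Aut(N) is an isomorphism of *topological* groups. We let G act on N through α.

Choose $y_*\in M$ above dcl(∅). There are $b_*\in N$ and $x_*\in M$ with $G_{x_*}\le G_{b_*}\le G_{y_*}$. Thus $y_*=\lambda(x_*)$ for a Skolem term λ. Put $X=Gx_*$ and define an equivariant map

$$\theta:X\to N,\qquad \theta(gx_*)=gb_*.$$

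If θ(x) = θ(x′), then λ(x) = λ(x′). For each $\psi\in\mathrm{tp}(x_*)$, the function λ is unbounded on ψ(M). Hence ψ(M) has arbitrarily large coded subsets on which λ is injective.

The key step is to write graphs of functions as intersections of two orbits.

**Lemma 3.1.** *Let d, m ∈ M be positive. There are coded sets Y₀, Y₁ ⊆ Z ⊆ X, with |Y₀| = d, |Y₁| = m and λ injective on Z, having the following property. For every coded function F: Y₁ → Y₀ there are coded f₀, f₁ ⊆ Z² such that F = f₀ ∩ f₁ and, for ε = 0, 1, all pairs in F have the same type over $f_\varepsilon$.*

*Proof.* Fix $\psi\in\mathrm{tp}(x_*)$ and a finite set Δ of formulas. It suffices to prove the statement with ψ(M) in place of X and Δ-types in place of types. Indeed, recursive saturation then gives Z, Y₀, Y₁ working for all ψ and Δ. A second application gives, for each F, sets f₀, f₁ working for all Δ.

Work inside M. Put $r=2^{|\Delta|}$, a = rd, $b=mr^a$ and k = a + ab. List a k-element set s increasingly as

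$$x_0<\dots<x_{a-1}<y_{0,0}<y_{0,1}<\dots<y_{b-1,a-1},$$

with the indices (p,q) in lexicographic order. Put

$$f(s)=\{(y_{p,q},x_q):p<b,\ q<a\}.$$

Colour s by the b × a matrix whose (p,q) entry is the Δ-type of $(y_{p,q},x_q)$ over f(s).

By the finite Ramsey theorem, which PA proves, there is a homogeneous Z ⊆ ψ(M) of size (d+m+1)(2k+1) on which λ is injective. The common matrix has m equal rows $p_0<\dots<p_{m-1}$. There are d columns $q_0<\dots<q_{d-1}$ in which these rows have one and the same entry.

Choose subsets Y₀ < Y₁ of Z of sizes d and m. Leave at least 2k elements of Z before Y₀, after Y₁, and between any two consecutive elements of Y₀ ∪ Y₁.

Suppose F sends the i-th element of Y₁ to the ρ(i)-th element of Y₀. There is room to choose k-element sets s₀, s₁ ⊆ Z with s₀ ∩ s₁ = Y₀ ∪ Y₁ such that, in both sets:

- the l-th element of Y₀ occupies position $x_{q_l}$;
- the i-th element of Y₁ occupies position $y_{p_i,q_{\rho(i)}}$.

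Then $f_\varepsilon=f(s_\varepsilon)$ are as required. ∎

A map h defined on [0,d) *commutes with* a subgroup $H\le G_d$ if h(gx) = gh(x) for all g ∈ H and x < d.

**Lemma 3.2.** *For each nonstandard d ∈ M there is an injection j: [0,d) → N, commuting with an open subgroup, such that:*

1. *j(R) is closed for every M-definable R ⊆ [0,d)ⁿ with n ≤ 3;*
2. *j⁻¹(B) is M-definable for every N-definable B ⊆ N.*

*Proof.* Apply Lemma 3.1 with m = d³. Let j(i) be the image under θ of the i-th element of Y₀. This map is injective and commutes with the stabilizer of the code of Y₀.

(1) Let F, f₀, f₁ be as in Lemma 3.1. Choose $c_\varepsilon\in N$ and $w_\varepsilon\in M$ with

$$G_{w_\varepsilon}\le G_{c_\varepsilon}\le G_{f_\varepsilon}.$$

By Lemma 2.1, after moving $c_\varepsilon$ and $w_\varepsilon$ by an element of $G_{f_\varepsilon}$, we may assume that all pairs in F have the same type over $w_\varepsilon$. For p ∈ F we then have $F\subseteq G_{c_\varepsilon}p\subseteq f_\varepsilon$. So $F=G_{c_0}p\cap G_{c_1}p$. Both orbits lie in Z², where θ is injective. Hence

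$$\theta(F)=G_{c_0}\theta(p)\cap G_{c_1}\theta(p),$$

and this set is closed.

Given a nonempty R, choose coded F₁, …, Fₙ: Y₁ → Y₀ such that (F₁(y), …, Fₙ(y)) ranges over the copy of R in Y₀ⁿ. Then

$$j(R)=\Big\{\bar v:\exists u\ \bigwedge_l\,(u,v_l)\in\theta(F_l)\Big\},$$

which is closed by (C1).

(2) Choose a ∈ M such that $G_a$ commutes with j and preserves B. By recursive saturation there is a coded sequence $(A_i)_{i<d}$ whose standard terms list all a-definable subsets of [0,d). Let E(i,x,y) say that x and y belong to the same sets $A_k$ for k < i. By (1), the set

$$C=\{j(i):\exists x,y\,(E(i,x,y)\wedge j(x)\in B\wedge j(y)\notin B)\}$$

is closed.

If i is nonstandard, E(i,x,y) implies that x and y lie in one $G_a$-orbit, so j(i) ∉ C. If i is standard, $G_a$ fixes j(i). Thus C ⊆ dcl(c) for any c ∈ N with $G_c\le G_a$, and C is finite by (C3). Take a standard i with j(i) ∉ C. Then j⁻¹(B) is a Boolean combination of $A_0,\dots,A_{i-1}$. ∎

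A *local isomorphism* is a bijection [0,d) → [0,d′) between initial segments that commutes with an open subgroup and is an isomorphism for < and the graphs of + and ×.

**Lemma 3.3.** *For each nonstandard d ∈ M there is a local isomorphism from [0,d) onto an initial segment of N.*

*Proof.* Take j from Lemma 3.2 and let P be its range, a closed set. By (C2), the order transported to P is the restriction of a definable relation ≺. By (C2) again, there is a definable W ⊇ P such that:

- ≺ linearly orders W, with endpoints j(0) and j(d−1);
- no element of W lies strictly between j(i) and j(i+1), for any i < d−1.

For the second condition, note that the set of w with u ≺ w ≺ v for some (u,v) in the image of the successor relation is closed and disjoint from P.

For w ∈ W, the set {i : j(i) ⪯ w} is M-definable by Lemma 3.2(2), so it has a largest element i. The two conditions force w = j(i). Thus P = W is definable. By (C2), the image of every definable relation of arity at most 3 is now definable.

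By Lemma 3.2(2), every nonempty definable subset of P has a least and a greatest element. Iterate the successor function of P inside N, starting at j(0). The range of this iteration has a greatest element, so the iteration stops at j(d−1). It omits nothing, since a least omitted element would be the successor of an element of the range. We obtain a definable order isomorphism e: [0,d′) → P.

The map e⁻¹j commutes with an open subgroup and preserves the order. It carries the graphs of + and × to definable relations on [0,d′) satisfying the recursion equations for + and ×. By induction in N, these relations are the graphs of + and ×. ∎

**Lemma 3.4.** *There is a PA-definable increasing function B with the following property. If e ∈ M is nonstandard and d ≥ B(e), then every local isomorphism h from [0,d) onto an initial segment of M is the identity on [0,e).*

*Proof.* Using Gödel's β-function, choose B(e) > e² so that every coded partial function u from [0,e²) to [0,e) has the form

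$$u(v)=\mathrm{rem}(a,\,1+(v+1)b),\qquad\text{with } a<B(e),\ 1+e^2b<B(e).$$

Suppose h commutes with $G_c$. By the pigeonhole principle and recursive saturation, some coded W ⊆ [0,e²) of size e lies in a single $G_c$-orbit. For w ∈ W we have h(w) ∈ dcl(c,w). By equivariance, one Skolem term computes h on the whole orbit. Hence h restricted to W is definable.

Let u: W → [0,e) be the increasing bijection, coded by a and b as above. For v ∈ W,

$$h(u(v))=\mathrm{rem}\big(h(a),\,1+(h(v)+1)h(b)\big).$$

So h is definable on [0,e). It preserves 0 and successor, and is therefore the identity there. ∎

**Proposition 3.5.** *Theorem A holds when α is a homeomorphism.*

*Proof.* Let e be nonstandard, and let ι₁, ι₂ be local isomorphisms from M to N whose domains include [0,B(e)). Say the range of ι₁ is contained in that of ι₂. Lemma 3.4, applied to ι₂⁻¹ι₁, shows that ι₁ and ι₂ agree on [0,e).

By Lemma 3.3, these restrictions combine into an embedding ι of M onto an initial segment of N. Conjugates of local isomorphisms are local isomorphisms, so ι is G-equivariant.

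By symmetry there is an equivariant embedding ι′ of N onto an initial segment of M. By Lemma 3.4, ι′ι and ιι′ are identities. The same lemma gives uniqueness. ∎

## 4. Every isomorphism is continuous

A proper cut I is *strong* if for each definable function f there is e > I such that, for i ∈ I, f(i) ∈ I iff f(i) < e. Every nonstandard model of PA has a nonstandard strong cut, and strong cuts are closed under exponentiation [KP]. Fix a nonstandard strong cut I of M, and let Γ ≤ G be its pointwise stabilizer.

**Proposition 4.1.** *Every subgroup of countable index in Γ is open in Γ.*

This proposition appears in Bahrami's preprint [B, Theorem A], extending Lascar [L2]. We include a proof in §§4.2–4.3. It follows Lascar's strategy, with a different construction of existentially closed tuples.

### 4.1 Proof of Theorem A

Let M(x) be the least elementary cut containing x. We use two classical results.

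- *Smoryński's theorem* [KS, Theorem 8.4.2]: every cut closed under exponentiation is the largest initial segment fixed pointwise by some automorphism.
- *The Moving Gaps Lemma* [KKK; KS, Chapter 8]: if g ∈ G and gM(x) = M(x) for all sufficiently large x, then g = 1.

Let α be an abstract isomorphism. Open subgroups of Aut(N) have countable index, so α is continuous on Γ by Proposition 4.1.

Suppose gₙ → 1 and α(gₙ) → α(g). Fix a > I, and let k ∈ G fix [0,a] pointwise. For large n, gₙ fixes a, so gₙkgₙ⁻¹ also fixes [0,a] pointwise. These conjugates converge to k in Γ. Hence α(gkg⁻¹) = α(k), and g commutes with k.

Consequently g preserves the largest initial segment fixed pointwise by k. By Smoryński's theorem, g preserves M(x) for every x > a. So g = 1.

Thus α has closed graph. The closed graph and open mapping theorems for Polish groups show that α is a homeomorphism. Proposition 3.5 completes the proof. ∎

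### 4.2 Amalgamation over I

Strength has two immediate consequences.

- **(S1)** If the standard terms of a coded sequence lie above I, they have a lower bound above I.
- **(S2)** If A is definable, then {s ∈ I : (s,t) ∈ A for all t ∈ I} is the intersection of I with a coded set. To see this, apply strength to the least counterexample t.

We also use the following fact.

- **(S3)** z′ ∈ Γz if and only if $z\sim_e z'$ for some e > I.

The forward direction follows from overspill for each formula, recursive saturation and (S1). The converse is the Kotlarski–Smoryński–Vencovská back-and-forth lemma, valid for every cut closed under exponentiation [KS, §8.4].

Let Γ act on Γⁿ by simultaneous conjugation.

**Lemma 4.2.** *Let V ≤ Γ be an open subgroup and let O ⊆ Γⁿ be nonempty and open. There is a nonempty open O′ ⊆ O such that V·W₁ meets W₂ for all nonempty open W₁, W₂ ⊆ O′.*

*Proof.* We may assume that $V=\Gamma_p$ and $O=\{\bar g:g_la=b_l\text{ for }1\le l\le n\}$. Fix e > I with $a\sim_e b_l$ for all l.

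**Step 1: a sequence of colourings.** There is m > I, above a, p and the $b_l$, with $(m,a)\sim_e(m,b_l)$ for all l. Indeed, for finitely many formulas φ(x,z,j), the usual MacDowell–Specker lemma gives an unbounded ∅-definable set on which each φ(·,z,j) is eventually constant. The eventual value is a ∅-definable condition on (z,j). So every large element of that set works for these formulas, and recursive saturation gives m.

Choose a coded sequence $c=(m_i,\chi_i)_{i<m}$ with the following properties, where $c_i$ denotes the sequence of its first i terms.

- **(T1)** m₀ = m, and $m_i>\tau(m_{i-1})$ for every Skolem term τ and every i > 0.
- **(T2)** $\chi_i:[0,m_i]\to[0,2^{i^2})$. For nonstandard i, if $\chi_i(z)=\chi_i(z')$ then $(c_i,z)\sim_i(c_i,z')$.

To obtain c, impose the condition in (T2) for the k-th formula at all i > k. This gives a recursive type over m. Each finite part is satisfied by recursion on i, letting $\chi_i$ record at most i² truth values.

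By Lemma 2.1 we may also assume $(c,a)\sim_e(c,b_l)$ for all l. Let Γ₀ ≤ Γ be the subgroup fixing $c_i$ for every i ∈ I.

**Step 2: a maximal set of requests.** Recursively enumerate the formulas $\varphi_k(x_0,\dots,x_n,p,j)$. By recursive saturation choose a coded sequence of sets $\rho_i\subseteq[0,m_i]^{n+1}$, i < m, with $\rho_0=\{(a,b_1,\dots,b_n)\}$ and

$$\rho_i=\{\bar x\le m_i:\varphi_k(\bar x,p,j)\}\quad\text{whenever } i=1+\langle k,j\rangle\text{ with }k\text{ standard}.$$

A *selector* for a coded set s is a tuple ū = (u₀, …, uₙ) of coded functions on s with $\bar u(i)\in\rho_i$ for all i ∈ s. It is *t-good* if s ⊆ [0,t) and $\chi_t(u_0)=\dots=\chi_t(u_n)$. By (T1), the codes of these functions lie in the domain of $\chi_t$.

Call s ∈ I *consistent* if it has a selector whose members lie in one Γ₀-orbit. This is equivalent to having a t-good selector for every t ∈ I with s ⊆ [0,t). One direction holds because Γ₀ fixes $\chi_t$ and its colours. The other follows from overspill, (T2) and (S3).

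By (S2), the consistent sets are the members of I ∩ A for some coded A. Both ∅ and {0} are consistent. Define Σ ⊆ [0,m) by recursion in M:

$$i\in\Sigma\iff(\Sigma\cap[0,i))\cup\{i\}\in A.$$

For each t ∈ I, the set Σ ∩ [0,t) is consistent, so it has a t-good selector. By overspill there are $t_*>I$ and a $t_*$-good selector ū for $\Sigma\cap[0,t_*)$. Put

$$O'=\{\bar g\in\Gamma^n: g_lc_{t_*}=c_{t_*}\text{ and }g_lu_0=u_l\text{ for all }l\}.$$

This set is open, and it is nonempty by (T2) and (S3). It is contained in Γ₀ⁿ. Since 0 ∈ Σ, it is contained in O.

**Step 3: existential closedness.** *Suppose $\bar g\in O'$, x ∈ M, j ∈ I and $\varphi_k(x,g_1x,\dots,g_nx,p,j)$. Then i = 1 + ⟨k,j⟩ belongs to Σ, and hence $\varphi_k(\bar u(i),p,j)$ holds.*

Put s = Σ ∩ [0,i), and let $v_l$ be the restriction of $u_l$ to s. Then $g_lv_0=v_l$. Suppose i ∉ Σ. Then s ∪ {i} has no t-good selector for some t ∈ I with t > i.

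Let S be the coded set of all functions $s\to[0,m_{i-1}]$, and put $r=2^{t^2}$. Say that a colouring χ of [0,m′] × S *blocks* a tuple $(\bar v',p',j')\in S^{n+1}\times[0,m]^2$ if there is no $\bar x\le m'$ with

$$\varphi_k(\bar x,p',j')\quad\text{and}\quad\chi(x_0,v'_0)=\dots=\chi(x_n,v'_n).$$

Let E be the set of tuples blocked by the r-colouring $\chi(x',v)=\chi_t(v\cup\{(i,x')\})$ of $[0,m_i]\times S$. Then $(\bar v,p,j)\in E$, and Γ₀ fixes S, E and r.

Consider the least m′, if there is one, such that no r-colouring of [0,m′] × S blocks all of E. It is a definable function of (S,E,r), and these codes are bounded by a Skolem term in $m_{i-1}$. So (T1) would give $m'<m_i$. This is impossible, because restrictions of χ block all of E. Hence there is no such m′.

The blocking colourings therefore form an unbounded, finitely branching tree in the sense of M. Its leftmost unbounded branch is an r-colouring χ\* of M × S that blocks all of E and is definable from (S,E,r). Each $g_l$ fixes these parameters and all the colours. So

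$$\chi^*(g_lx,v_l)=\chi^*(x,v_0)\quad\text{for all }l.$$

This contradicts the blocking of $(\bar v,p,j)$.

**Step 4: amalgamation.** Take $\bar g\in W_1$ and $\bar h\in W_2$. Choose x and y so that every tuple agreeing with $\bar g$ at x lies in W₁, and every tuple agreeing with $\bar h$ at y lies in W₂. Put $\bar x=(x,g_1x,\dots,g_nx)$. By (S3) and pairing, after decreasing e > I we have

$$(u_0,y,i)\sim_e(u_l,h_ly,i)\quad\text{for all }i<e\text{ and all }l.$$

For standard k, let $e_k$ be the largest j ≤ e with this property: for some i < e, the tuples ū(i) and $\bar x$ agree on $\varphi_{k'}(\cdot,p,j')$ for all k′ ≤ k and j′ < j.

When j ∈ I, the pattern of these truth values for $\bar x$ is coded in I. It is therefore expressed by one formula with parameters p and a member of I. Step 3 shows that some ū(i) with i ∈ I has this pattern. Hence $e_k>I$.

By recursive saturation the sequence $(e_k)$ is coded, so it has a lower bound e′ > I by (S1). Recursive saturation now gives a single i < e with $(\bar u(i),p)\sim_{e'}(\bar x,p)$.

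By (S3) there are v ∈ V with $v\bar x=\bar u(i)$ and $f_l\in\Gamma$ with $f_l(u_0(i),y)=(u_l(i),h_ly)$. Then $\bar f\in W_2$ and $v^{-1}\bar fv\in W_1$. ∎

### 4.3 Proof of Proposition 4.1

We use the tree argument of [HHLS].

Fix an open subgroup V. In each O′ given by Lemma 4.2, comeagre many tuples have V-orbit dense in O′. So, for comeagre many $\bar g\in\Gamma^n$, the set $V\cdot\bar g$ is somewhere dense for every open subgroup V. By [KR, Proposition 3.2], this property implies that every $V\cdot\bar g$ is nonmeagre. Call such tuples *generic*.

If $\bar g$ is generic, then $V\cdot\bar g$ is comeagre in a neighbourhood of $\bar g$. Hence every generic tuple sufficiently close to $\bar g$ is V-conjugate to it.

Call a generic tuple, possibly empty, *extendible* if comeagre many of its extensions of each length are generic. The empty tuple is extendible. By the Kuratowski–Ulam theorem, comeagre many one-term extensions of an extendible tuple are extendible.

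Suppose H ≤ Γ has countable index and is not open. Then H is nonmeagre, so its closure is open and differs from H. Both H and its complement are nonmeagre in every nonempty open subset of that closure. Consequently, for every extendible $\bar g$ and open subgroup V, there are h₀ ∈ H, h₁ ∉ H and v ∈ V such that:

- both $(\bar g,h_0)$ and $(\bar g,h_1)$ are extendible;
- v commutes with the entries of $\bar g$, and vh₀v⁻¹ = h₁.

Iterate this along the binary tree. At a node s we have a tuple $\bar g_s$, and we obtain $h_{s0}$, $h_{s1}$, $v_s$. Put

$$\bar g_{s\varepsilon}=(\bar g_s,h_{s\varepsilon}),\qquad f_\emptyset=1,\qquad f_{s0}=f_s,\qquad f_{s1}=v_sf_s.$$

Choose the $v_s$ small enough that the $f_s$ converge along every branch ξ, to $f_\xi$ say.

If ξ extends s0 and η extends s1, then

$$f_\xi^{-1}h_{s0}f_\xi=f_s^{-1}h_{s0}f_s=f_\eta^{-1}h_{s1}f_\eta.$$

So $f_\eta f_\xi^{-1}$ conjugates an element of H to an element outside H, and is not in H. Thus H has continuum many cosets, a contradiction. ∎

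## 5. Categories of models

Fix T, T′ and Φ as in Theorem B.

### 5.1 Set-up

Let U ⊨ T be ℵ₁-saturated and strongly ℵ₁-homogeneous. Equivalently, every countable model embeds in U, and any two embeddings of a countable model into U differ by an automorphism. The countable models are the ℵ₁-presentable objects, so V = Φ(U) has the same properties. In particular, T′ is complete.

Identify G = Aut(U) with Aut(V) through Φ. For countable L ≺ U, let L′ ≺ V be the image of Φ(L) in V. The pointwise stabilizers $G_L$ and $G_{L'}$ coincide. The map L ↦ L′ preserves inclusion, and every countable elementary submodel of V is some L′.

Fix a countable K ≺ U and put $H=G_K$. In §§5.1–5.3, *definable* means definable over K or K′, and *closed* means type-definable over K or K′, in at most countably many variables. Projections of closed sets are closed. The H-orbits are exactly the complete types.

A *model orbit* is the H-orbit X of an ω-sequence $x=(x^0,x^1,\dots)$ enumerating a model L with K ⊆ L ≺ U. Repetitions are allowed. An enumeration of L′ has the same stabilizer as x, so there is an equivariant bijection θ from X onto an H-orbit of sequences in V. Fix one for each X, and extend θ coordinatewise to products.

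Kuratowski pairing gives ∅-definable functions π₀, π₁: U → U with (π₀,π₁) onto U². Write ev(z,y) = x if x is the unique element such that some w ∈ z has π₀w = y and π₁w = x. Every finite partial function on U is ev(z,·) for some z.

**Lemma 5.1.** *For every countable L ≺ U there are $G_L$-orbits A, B ⊆ U such that every element of U is ev(a,b) for some a ∈ A and b ∈ B.*

*Proof.* Enumerate L as $(l_i)$, and take distinct realizations $b_i$ of a nonalgebraic type over L. By saturation there is a with $\mathrm{ev}(a,b_i)=l_i$ for all i. Let A and B be the orbits of a and b₀. The set of values of ev on A × B is type-definable over L and contains L. Since L ≺ U, it is all of U. ∎

### 5.2 Recovering formulas from orbits

An *invariant type* is an H-invariant complete type over U. Every type over K extends to one, for example to a coheir. The next lemma is a finite form of the "broom" argument of Chernikov–Kaplan [CK] and Hanson [H].

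**Lemma 5.2.** *Let $p_0,\dots,p_{m-1}$ be invariant types extending the type of an H-orbit X. Call $(b_0,\dots,b_{i-1})$ good if $b_l\models p_l|Kb_{<l}$ for every l < i. For each r ≥ 1 there is a finite sequence from X such that every r-colouring of its positions has a monochromatic good subsequence of length m.*

*Proof.* For r = 1, take a good sequence. Suppose $C=(c_1,\dots,c_s)$ works for r colours, and add a new colour, red. We construct sequences $B_i$ such that each colouring of $B_i$ has either a red good subsequence of length i, or a subsequence that is H-conjugate to C and has no red term. Then $B_m$ works for r + 1 colours.

Let B₀ be empty. Given $B_i$, take $b\models p_i|KB_i$ and $g_l\in H$ with $g_lb=c_l$. Let $B_{i+1}$ be the concatenation of $g_1B_i,\dots,g_sB_i,C$.

If the second alternative fails for $B_{i+1}$, some $c_l$ in the last block is red, and $g_lB_i$ contains a red good sequence of length i. By invariance, $c_l$ extends it to a good sequence. ∎

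**Proposition 5.3.** *If R is a relatively definable subset of a product X₁ × ⋯ × Xₙ of model orbits, then θ(R) is closed.*

*Proof.* We may assume n ≥ 2 and R ≠ ∅. Let R be defined by a formula φ in the first t coordinates of each factor. Choose tuples $\bar a_i\in R$, i < ω, whose types are dense among the types in R. Fix a model orbit Y whose sequences y have y⁰ ∉ K.

There is a partial type Λ(z) over K whose realizations enumerate elementary submodels containing K, and such that any values of the even coordinates extend to a realization. To obtain it, assign distinct odd coordinates as Henkin witnesses for all formulas in earlier coordinates.

We claim there are sequences z₁, …, zₙ and, for i < ω, sequences $y_i$ and tuples $\bar x_i=(x_{i,1},\dots,x_{i,n})$ satisfying these conditions:

1. $\Lambda(z_k)$ holds, $y_i\in Y$, and $\bar x_i\equiv_K\bar a_i$.
2. $(z_k,y_i,x_{i,k})\equiv_K(z_k,y_0,x_{0,k})$.
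3. $\mathrm{ev}(z_k^{2l},y_i^0)=x_{i,k}^l$ for l < t.
4. For every v, if all the values $\mathrm{ev}(z_k^{2l},v)$ with 1 ≤ k ≤ n and l < t are defined, then they satisfy φ.

By saturation, it suffices to treat i < m and a finite set Δ of formulas in (2).

Extend $\mathrm{tp}(\bar a_i/K)$ to an invariant type $p_i$, and take $\bar x_i\models p_i|K\bar x_{<i}$. Let q be an invariant extension of the type of Y. Since q is nonalgebraic in its first coordinate, the terms of a Morley sequence of q have distinct first coordinates.

For each k, apply Lemma 5.2 with $r=2^{|\Delta|}$ to the restrictions of the $p_i$ to the k-th factor. This gives a sequence $B_k=(b_e)$. Take a Morley sequence $(w_e)$ of q over $KB_k$, of the same length. Choose $z_k\models\Lambda$ so that, for l < t, the function $\mathrm{ev}(z_k^{2l},\cdot)$ is exactly $w_e^0\mapsto b_e^l$.

Colour e by the Δ-type of $(z_k,w_e,b_e)$, and take a monochromatic good subsequence of length m. All good sequences of length m have the same type over K. After moving $z_k$, $(w_e)$ and $B_k$ by an element of H, we may therefore assume that this subsequence is $(x_{i,k})_{i<m}$. Call its positions *distinguished*.

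Now take one long Morley sequence of q over KB₁⋯Bₙ. For each k choose an increasing subsequence of the length of $B_k$. Arrange that the distinguished positions carry the same terms $y_0,\dots,y_{m-1}$ for every k, and that different subsequences share no other terms.

The k-th subsequence has the same type over $KB_k$ as the sequence $(w_e)$ used for $B_k$. Move $z_k$ by an automorphism over $KB_k$ taking $(w_e)$ to that subsequence. Then (1), (3) and the Δ-part of (2) hold. The common domain of the functions in (4) is $\{y_i^0:i<m\}$, so (4) holds too. This proves the claim.

Let O be the H-orbit of (z₁, …, zₙ), and let $O_k$ be the H-orbit of $(z_k,y_0,x_{0,k})$. Then

$$R=\Big\{\bar x:\ \exists\bar z\in O\ \exists y\ \bigwedge_k\,(z_k,y,x_k)\in O_k\Big\}.\tag{$*$}$$

Indeed, the right side is contained in R by (3) and (4). It is closed, and it contains every $\bar a_i$ by (1) and (2). By density it equals R.

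All the variables in (∗) range over model orbits. So θ(R) is defined by the same expression in the orbits θ(O) and $\theta(O_k)$, and is closed. ∎

### 5.3 A definable copy of U in V

By Lemma 5.1, there are model orbits X and Y such that π(x,y) = ev(x⁰,y⁰) maps a relatively definable set D ⊆ X × Y onto U.

Transport the kernel of π to θ(D). By Proposition 5.3, both this equivalence relation and its complement in θ(D)² are closed. By compactness it is the restriction of a definable equivalence relation in finitely many coordinates. Passing to the quotient gives an H-equivariant bijection

$$j:U\to P,$$

where P is a closed subset of an imaginary sort S of V with K′ named.

By Proposition 5.3, j sends definable relations to closed relations. It therefore induces a continuous bijection from the space of types in Pⁿ to the space of types in Uⁿ. These spaces are compact Hausdorff, so the bijection is a homeomorphism. This proves:

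**(P1)** *Under j, the definable relations on U correspond exactly to the relatively definable relations on P.*

By compactness, the transports of π₀ and π₁ extend to definable functions S → S, which we denote by the same symbols.

Each element b of $V^{eq}$ is fixed by $G_L$ for some countable model L ⊇ K. That group is the pointwise stabilizer of K′ ∪ j(L), so b ∈ dcl(K′ ∪ P). Using pairing, we obtain:

**(P2)** *Every element of $V^{eq}$ is h(p) for some p ∈ P and some definable function h on S.*

**Lemma 5.4.** *P is definable.*

*Proof.* We first show that, for some definable h: S → S, the set h(P) contains a definable superset of P. Suppose not.

Call a definable W ⊆ S *large* if P ⊆ g(W) for some definable g: S → S. The sort S is large. We show that, for every large W and every definable h: S → S, some large W′ ⊆ W is disjoint from h(P).

Let g witness that W is large. The definable set {(π₀gw, π₁gw) : w ∈ W} contains P². By compactness it contains C² for some definable C ⊇ P. By assumption, the closed set π₀gh(P) does not contain C. Since K′ is a model, there is a definable point a ∈ C outside π₀gh(P). Then

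$$W'=\{w\in W:\pi_0gw=a\}$$

is disjoint from h(P), and π₁g witnesses that it is large.

There are only countably many definable h. So we obtain a decreasing sequence of large sets whose intersection misses every h(P). The intersection is nonempty by saturation, contradicting (P2).

Thus P ⊆ C ⊆ h(P) for some definable C and h. The relation h(p) = p′ on P is relatively definable. By (P1), its projection Q = {p ∈ P : h(p) ∈ P} is also relatively definable, because the corresponding projection is definable in U. Hence

$$C\setminus P=C\cap h(P\setminus Q)$$

is closed. Both P and C ∖ P are closed, so P is definable. ∎

### 5.4 Proof of Theorem B(a)

We use the following criterion. Suppose J is a bijection from U onto a ∅-definable set Q of $V^{eq}$, under which ∅-definable relations correspond in both directions. Suppose also that V ⊆ dcl(Q). *Then J is part of a piecewise bi-interpretation.*

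Indeed, by compactness each sort of V is covered by the images of finitely many ∅-definable partial functions on powers of Q. Use their domains as pieces. Pull back equality and the relations of V along these functions and J. This interprets V piecewise in U.

The covering functions define the isomorphism between V and its copy under the composite interpretation. The corresponding isomorphism for U has a graph whose J-image is ∅-definable in V. So it is ∅-definable in U.

With K and K′ named, the criterion applies to j by (P1), (P2) and Lemma 5.4. Every countable model of T embeds in U, so (a) follows. ∎

### 5.5 Proof of Theorem B(b) and Corollary C

From now on "definable" allows arbitrary parameters. By (P1) and (P2), j identifies the definable relations on U with those on P.

Let 𝓡 be a finite set of relations witnessing that T has no definable symmetries. We may assume that it contains the graph of ev. Choose a finite tuple c from K′ over which P and all j(R), R ∈ 𝓡, are defined. Write $P_c$ for the resulting 𝓡-structure. For g ∈ G, the map

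$$j_g=gjg^{-1}:U\to P_{gc}$$

is an 𝓡-isomorphism.

**The map $t_g=j_gj^{-1}:P_c\to P_{gc}$ is definable.** Take a countable model L containing K and gK. Then j and $j_g$ commute with $G_L$. Let A and B be given by Lemma 5.1. The graphs of $t_g$ on j(A) and on j(B) are $G_L$-orbits, so they are type-definable over L′.

Every element of $P_c$ is ev(a,b) with a ∈ j(A) and b ∈ j(B), and $t_g$ preserves ev. Hence the whole graph of $t_g$ is type-definable. Since $t_g$ is a total function on a definable set, the complement of its graph is type-definable as well. So $t_g$ is definable.

**Removing c.** If gc = c, then $t_g$ is a definable automorphism of $P_c$, so it is the identity. Thus $j_g$ depends only on gc.

For any conjugates c₁, c₂ of c there is now a unique definable 𝓡-isomorphism $t_{c_1,c_2}:P_{c_1}\to P_{c_2}$. By uniqueness it is definable over c₁c₂, and

$$t_{c_2,c_3}\,t_{c_1,c_2}=t_{c_1,c_3}.$$

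Since 𝓡 is finite, it is a first-order condition that a given formula defines an 𝓡-isomorphism. By compactness, finitely many formulas suffice to define all the maps $t_{c_1,c_2}$, and they can be combined into one. By compactness again, that formula defines bijections satisfying the displayed identity for all parameters in some ∅-definable set C containing c.

Let Q be the quotient of $\bigsqcup_{c_1\in C}P_{c_1}$ by these bijections, and put J(u) = [c, j(u)]. Then Q is ∅-definable in $V^{eq}$, and J: U → Q is a bijection. It is G-equivariant, since

$$gJ(u)=[gc,\,j_g(gu)]=[c,\,j(gu)]=J(gu).$$

Definable relations correspond under J. A definable relation is ∅-definable exactly when it is G-invariant, so ∅-definable relations correspond too. Finally, $G_L$ is the pointwise stabilizer of J(L), so V ⊆ dcl(Q). The criterion of §5.4 gives a piecewise bi-interpretation of T and T′.

**Identifying Φ.** Let Ψ: Mod(T) → Mod(T′) be the semantic dual of this bi-interpretation. It is an equivalence [Z], and the construction gives a G-equivariant isomorphism η: Ψ(U) → Φ(U).

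Let e: L → U be an embedding of a countable model. The images of Ψ(e) and Φ(e) are the fixed-point sets of {g : ge = e}, because elementary submodels are definably closed. So there is a unique isomorphism $\eta_L$ with $\Phi(e)\eta_L=\eta\Psi(e)$.

Any two choices of e differ by an element of G. Hence $\eta_L$ is independent of e and natural in L. Every model is the directed colimit of its countable elementary submodels, and both functors preserve these colimits. So the $\eta_L$ extend to a natural isomorphism Ψ ≅ Φ. ∎

*Proof of Corollary C.* The connected components of the category of models of a theory are the categories of models of its completions. An equivalence matches components, and Theorem B makes matched completions piecewise bi-interpretable. In PA and ZF, pieces and tuples can be coded, so this is ordinary bi-interpretability. By [V] and [E], matched completions are equal. The two theories therefore have the same completions. ∎

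### 5.6 The hypothesis on symmetries is needed

The following example uses discontinuous maps of profinite groups, as in [BEKP].

Let T be the theory of the hereditarily finite sets over a set of atoms $\bigsqcup_{n\ge0}A_n$, where each $A_n$ has two elements. Include predicates for the set of atoms and for each $A_n$. This is a complete Vaught theory. Swapping the two elements of A₀ induces a ∅-definable involution σ, which commutes with all elementary embeddings.

In each model, choose an ordering of each $A_n$ with n ≥ 1. An elementary embedding f then has a parity vector $\varepsilon(f)\in(\mathbb Z/2)^\omega$, additive under composition. For a discontinuous homomorphism $\chi:(\mathbb Z/2)^\omega\to\mathbb Z/2$, the rule

$$\Phi(f)=\sigma^{\chi(\varepsilon(f))}f$$

defines an automorphism of Mod(T) that fixes all objects. It acts discontinuously on the automorphism group of the standard model. Semantic duals act continuously on automorphism groups, so no interpretation induces Φ.
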